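\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Question}[Theorem]{Question}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Met}{Met}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\reg}{\mathrm{reg}}

\begin{document}

\title[Generic nondegeneracy of Ricci expanders]{Generic nondegeneracy of asymptotically conical Ricci expanders}
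\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for a generic smooth metric on the link of a cone of dimension $n\ge3$, every gradient expanding Ricci soliton asymptotic to the cone is nondegenerate. There is no assumption on curvature or topology, and isolated orbifold singularities are allowed. We also show that asymptotically conical gradient expanders form a Banach manifold near each one that has nonnegative scalar curvature or a generic link. In dimension four this supplies the regular values whose existence is left open in the degree theory of Bamler and Chen.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $n\ge3$ and let $M$ be a connected $n$-dimensional manifold, or an orbifold with isolated singularities. A metric $g$ and a vector field $V$ on $M$ form an \emph{expanding Ricci soliton} if
\begin{equation}\label{eq:soliton}
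\Lie_Vg=2\Ric_g+g .
\end{equation}
The soliton is \emph{gradient} if $V=\nabla f$. Let $N$ be a closed $(n-1)$-manifold, possibly disconnected, and let $\Met(N)$ be the space of smooth metrics on $N$ with the $C^\infty$ topology. Each $\gamma\in\Met(N)$ is the link of a cone metric $g_\gamma=dr^2+r^2\gamma$. We call a gradient soliton $(M,g,f)$ an \emph{expander asymptotic to $g_\gamma$} if the complement of a compact set is identified with $(r_0,\infty)\times N$ in such a way that
\begin{equation}\label{eq:ac}
\nabla f=\tfrac r2\partial_r,\qquad |\nabla^j(g-g_\gamma)|=O(r^{-2-j})\quad\text{for all }j\ge0 .
\end{equation}
A complete gradient expanding soliton whose curvature decays quadratically, with derivatives, is of this form \cite{CDS}.

An expander generates a self-similar Ricci flow coming out of its cone. For this reason expanders are the expected models for continuing a Ricci flow through a conical singularity \cite{GS,BC}. A cone may have several expanders \cite{AK}. Their deformations are governed by the \emph{Einstein operator} on symmetric $2$-tensors,
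\[
Lh=\Delta_fh+2\Rm(h),\qquad \Delta_f=\Delta+\nabla_{\nabla f}.
\]
We write $\Ker L$ for its kernel in $L^2(e^fdv)$, and we call the expander \emph{nondegenerate} if $\Ker L=0$.

\begin{Question}\label{question}
Do asymptotically conical gradient expanders form a Banach manifold? For a generic cone, are all expanders asymptotic to it nondegenerate?
\end{Question}

Both parts are left open by R.~Bamler and E.~Chen \cite[Section~1.3]{BC}, who developed a degree theory for four-dimensional expanders. They point out that the space of gradient expanders might be singular, and that its projection to the space of cones might have no regular values. To get around this they pass to non-gradient solitons asymptotic to \emph{generalized cones}
\[
dr^2+r(dr\otimes\beta+\beta\otimes dr)+r^2\gamma,
\]
where $\beta$ is a one-form on $N$. They define their degree by a local construction in this larger space. It equals a signed count of gradient expanders over any regular value, if there is one.

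Nondegeneracy is known under curvature or holonomy assumptions. It was proved by A.~Deruelle \cite{De} for expanders with positive curvature operator, and by L.~Lavoyer and A.~Thompson \cite{LT} for K\"ahler expanders. For mean curvature flow, the analogue of Question~\ref{question} was answered by J.~Bernstein and L.~Wang \cite{BW}, following B.~White's theory for minimal submanifolds \cite{Wh}. Diffeomorphism invariance makes the Ricci case different, as we explain below.

In this paper we answer the second part of Question~\ref{question} affirmatively in all dimensions $n\ge3$. We answer the first part affirmatively under any one of three mild conditions, one of which is nonnegative scalar curvature. We begin with a definition. By Lemma~\ref{lem:trace}, each $h\in\Ker L$ has a \emph{tangential trace at infinity}
\[
\mathbf t(h)=\lim_{s\to\infty}s^{n-2}\,(e^fh)\big|_{\{s\}\times N},
\]
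which is a smooth symmetric $2$-tensor on $N$.

\begin{Definition}\label{def:transverse}
An expander is \emph{transverse} if the only $h\in\Ker L$ with $\mathbf t(h)=0$ is $h=0$.
\end{Definition}

Our first result shows that transversality gives the desired local structure. The function spaces and neighborhoods are specified in Theorem~\ref{thm:local}.

\begin{Theorem}\label{thm:criterion}
Let $(M,g_0,f_0)$ be a transverse expander. The solitons near $g_0$ that are asymptotic to a cone and are in DeTurck gauge form a smooth Banach manifold, and all of them are gradient. Up to isometry this manifold contains every expander near $g_0$. The map to the link metric is Fredholm of index zero, and the links of the degenerate expanders near $g_0$ form a nowhere dense subset of $\Met(N)$.
\end{Theorem}

The difficulty is to verify transversality. A variation of the cone detects only the tangential part of the leading term of $h$. If $Y$ is a vector field with Gaussian decay, then the leading term of $\Lie_Yg$ is a symmetric product of $dr$ and $Y$, and its tangential part is zero. So unique continuation for the equation $Lh=0$ does not by itself give transversality. The next result says that Lie derivatives are the only such tensors.

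\begin{Proposition}\label{prop:ucp}
Let $h\in\Ker L$ satisfy $\mathbf t(h)=0$. Then, outside a compact set, there is a vector field $Y=O(e^{-f})$ with
\[
h=\Lie_Yg,\qquad [Y,\nabla f]=\Div h-\tfrac12\nabla\tr h .
\]
\end{Proposition}

This is an infinitesimal counterpart of the unique continuation theorem of A.~Deruelle and F.~Schulze \cite{DS} for two expanders with the same cone. Their theorem does not apply here, because $h$ need not be tangent to a family of solitons. We use their gauge, in which the soliton vector field is held fixed. We then apply Carleman estimates to a coupled PDE--ODE system, a method used for shrinkers by B.~Kotschwar and L.~Wang \cite{KW}.

Continuing $Y$ into the interior gives the following. Here $M_\reg$ is the regular part of $M$.

\begin{Theorem}\label{thm:transverse}
An expander $(M,g,f)$ asymptotic to $g_\gamma$ is transverse if one of the following holds:
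\begin{enumerate}
\item[(a)] $N$ is connected and $\pi_1(N)\to\pi_1(M_\reg)$ is surjective;
\item[(b)] the universal cover of some component of $(N,\gamma)$ has no nonzero Killing field;
\item[(c)] $g$ has nonnegative scalar curvature.
\end{enumerate}
\end{Theorem}

Condition (b) involves only the cone, and it holds on an open dense set of links. This leads to our main result.

\begin{Theorem}\label{thm:generic}
Let $N$ be a closed manifold of dimension at least $2$. There is a residual set $\mathcal G\subset\Met(N)$ such that, for $\gamma\in\mathcal G$, every expander asymptotic to $g_\gamma$, on any manifold or orbifold $M$, is nondegenerate. For such $\gamma$ there are at most countably many of these expanders up to isometry.
\end{Theorem}

In dimension four, a cone has positive scalar curvature when its link has scalar curvature $R_\gamma>6$.

\begin{Corollary}\label{cor:degree}
Let $X$ be a compact $4$-orbifold satisfying the hypotheses of \cite[Section~1.3]{BC}, under which the expander degree $\deg_{\exp}(X)$ is defined. For a generic metric $\gamma$ on $\partial X$ with $R_\gamma>6$, the interior of $X$ carries finitely many expanders with nonnegative scalar curvature asymptotic to $g_\gamma$, modulo diffeomorphisms fixing $\partial X$. All of them are nondegenerate, and
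\[
\deg_{\exp}(X)=\sum(-1)^{\operatorname{index}(-L)},
\]
where the sum is over these expanders. Their number is odd when $X=D^4$, or when $X=D^4/\Gamma$ with $\Gamma\subset SO(4)$ acting freely on $S^3$.
\end{Corollary}

Two parts of the argument have precedents for Einstein metrics. Z.~An and L.-H.~Huang \cite{AH} use a Green-type identity to reduce generic nondegeneracy of the static extension problem to the fact that deformations with zero Cauchy data are Lie derivatives. M.~Anderson \cite{An} continues such a Lie derivative from the boundary into the interior under a hypothesis like (a). We do not claim the manifold structure at expanders that satisfy none of (a), (b), (c). Apart from Corollary~\ref{cor:degree}, our proofs do not rely on \cite{BC}.

The paper is organized as follows. Section~\ref{sec:prelim} contains the linear theory and the linearized soliton equation. In Section~\ref{sec:green} we construct the trace at infinity and prove a Green-type identity. Section~\ref{sec:local} proves Theorem~\ref{thm:criterion}, and Section~\ref{sec:ucp} proves Proposition~\ref{prop:ucp}. In Section~\ref{sec:generic} we prove Theorems~\ref{thm:transverse} and~\ref{thm:generic} and Corollary~\ref{cor:degree}.

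\section{Preliminaries}\label{sec:prelim}

\subsection{Basic definitions and notations}

Let $(M,g,f)$ be an expander asymptotic to $g_\gamma$ and put $V=\nabla f$. We identify vectors and one-forms by $g$. At a singular point, all local statements refer to a uniformizing chart. We extend $r$ to a smooth positive function on $M$ and write $\delta_\ell$ for the dilation $r\mapsto\ell r$.

After adding a constant to $f$, the standard soliton identities read
\begin{equation}\label{eq:identities}
\nabla V=\Ric+\tfrac12g,\qquad \Delta f=R+\tfrac n2,\qquad |V|^2=f-R-\tfrac n2 .
\end{equation}
Thus $\Delta_ff=f$. Since $f\to\infty$ at infinity, the maximum principle gives $f>0$. For any tensor $T$,
\begin{equation}\label{eq:conj}
\Delta_f(e^{-f}T)=e^{-f}\big(\Delta T-\nabla_VT-(R+\tfrac n2)T\big).
\end{equation}

We write $T\in S^p$ if $|\nabla^jT|=O(r^{p-j})$ for all $j$, and we put $S^{-\infty}=\bigcap_pS^p$. For example, $\Rm\in S^{-2}$, $V\in S^1$ and $f-r^2/4\in S^0$. Let $e_a$ be a local $\gamma$-orthonormal frame on $N$, and take components in the frame $(\partial_r,r^{-1}e_a)$. Then $T\in S^p$ means that the components and all their derivatives by $r\partial_r$ and $e_a$ are $O(r^p)$. In this frame
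\begin{equation}\label{eq:radial}
\nabla_V=\tfrac r2\partial_r+(\text{a matrix in }S^{-2}).
\end{equation}
Near infinity let $\nu=V/|V|$, so that $\nu-\partial_r\in S^{-2}$ and $\nabla_V\nu\in S^{-2}$. For a symmetric $2$-tensor $T$, we denote by $T^\top$ its restriction to $\nu^\perp$, extended by zero.

Fix $\alpha\in(0,1)$. For $\mu\in\{0,1\}$, let $C^{m,\alpha}_\mu$ be the space of tensors $u$ such that $r^\mu u$ is bounded in $C^{m,\alpha}$ on unit balls, uniformly over $M$. Define $C^m_\mu$ similarly, and put
\[
\X^m_\mu=\{u\in C^{m+2,\alpha}_\mu:\ \nabla_Vu\in C^{m,\alpha}_\mu\}
\]
with the graph norm. On vector fields we define
\[
P=\Delta_f-\tfrac12 .
\]
By the maximum principle for $|Y|^2$,
\begin{equation}\label{eq:Pinj}
PY=0\ \text{ and }\ Y\to0\text{ at infinity}\quad\Longrightarrow\quad Y=0 .
\end{equation}
The next lemma is of a known type; see \cite{Lu,De,BC}.

\begin{lemma}\label{lem:fredholm}
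Let $m\ge0$. The operator $P:\X^m_1\to C^{m,\alpha}_1$ on vector fields and the operator $\Delta_f-1:\X^m_0\to C^{m,\alpha}_0$ on functions are isomorphisms. The operator $L:\X^m_1\to C^{m,\alpha}_1$ is Fredholm of index zero.
\end{lemma}

\begin{proof}
Let $Q=\Delta_f-c$, where $c$ is a function that is bounded with all derivatives. Let $\phi_t$ be the flow of $-V/t$ with $\phi_1=\mathrm{id}$. For $t\in[\frac12,1]$, the Ricci flow $g_t=t\phi_t^*g$ is uniformly equivalent to $g$, with bounded derivatives, and $r\circ\phi_t$ is comparable to $r$. We have
\[
(\partial_t-\Delta_{g_t})\phi_t^*u=-t^{-1}\phi_t^*(Qu+cu+\nabla V*u).
\]
The interior parabolic Schauder estimates in the space variables \cite{Br} need no regularity in time of the right hand side. Applied on unit balls, they give
\[
\|u\|_{\X^m_\mu}\le C\big(\|Qu\|_{C^{m,\alpha}_\mu}+\|u\|_{C^0_\mu}\big)
\]
whenever the right hand side is finite.

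For large $A$, the function $b=(f+A)^{-1/2}$ satisfies $\Delta_fb\le\frac14b$ everywhere and $\Delta_fb\le-\frac14b$ near infinity. Hence $Qb\le-\frac14b$ if $c=\frac12$, or if $c=c_0$ for a suitable compactly supported function $c_0\ge0$. If $c=1$ and $\mu=0$, we take $b=1$ instead. Solving Dirichlet problems on an exhaustion and comparing $|u|$ with $b$, we obtain surjectivity of $Q$ in these three cases. Injectivity follows from the maximum principle. For $\mu=0$ we compare with $\varepsilon f^{1/2}$, using $\Delta_ff^{1/2}\le\frac12f^{1/2}$.

Finally, $L-(\Delta_f-c_0)$ has order zero and its coefficients lie in $S^{-2}$. So it is compact from $\X^m_1$ to $C^{m,\alpha}_1$.
\end{proof}

\subsection{Soliton deformations}

For an arbitrary metric and vector field put
\[
\E(g,V)=-2\Ric_g-g+\Lie_Vg,\qquad Bh=\Div h-\tfrac12\nabla\tr h .
\]
Recall that $-2D\Ric(h)=\Delta_Lh-\Lie_{Bh}g$, where $\Delta_L$ is the Lichnerowicz Laplacian. At an expander, \eqref{eq:identities} gives $L=\Delta_L+\Lie_V-1$. Therefore
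\begin{equation}\label{eq:lin}
D\E(h,Z)=Lh+\Lie_{Z-Bh}\,g .
\end{equation}
We call $(h,Z)$ a \emph{soliton deformation} if $D\E(h,Z)=0$. If $Lh=0$, then $(h,Bh)$ is a soliton deformation. By diffeomorphism invariance, so is $(\Lie_Yg,[Y,V])$ for any vector field $Y$. Since $B\Lie_Yg=\Delta Y+\Ric(Y)$, we have
\begin{equation}\label{eq:P}
B\Lie_Yg-[Y,V]=PY .
\end{equation}

\section{Green-type identity and the trace at infinity}\label{sec:green}

\begin{lemma}\label{lem:trace}
Suppose that $Lh=0$, and that $h\in L^2(e^fdv)$ or $h\in C^0_1$. Then $T=e^fh$ lies in $S^{-n}$, and
\[
T-r^{-n}a\in S^{-n-2}
\]
for a smooth tensor $a$ whose components are independent of $r$. In particular, $\Ker L$ is the kernel of $L$ on $\X^m_1$, the trace $\mathbf t(h)$ exists, and $\mathbf t(h)=0$ implies $T^\top\in S^{-n-2}$.
\end{lemma}

\begin{proof}
If $h\in L^2(e^fdv)$, interior estimates on balls of radius $1/r$ give $|h|\le Cr^{n/2}e^{-f/2}$. So we may assume that $h\in C^0_1$. We have $\Delta_f|h|\ge-C_0f^{-1}|h|$. By \eqref{eq:identities} and \eqref{eq:conj},
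\[
\Delta_ff^{-s}=f^{-s}\big(-s+O(f^{-1})\big),\qquad
\Delta_f(e^{-f}f^{-s})=e^{-f}f^{-s}\big(s-\tfrac n2+O(f^{-1})\big).
\]
Hence $b_1=e^{-f}(f^{-n/2}-f^{-(n+1)/2})$ and $b_2=f^{-1/4}$ are positive strict supersolutions of $\Delta_f+C_0f^{-1}$ near infinity. Since $|h|/b_2\to0$, the maximum principle gives $|h|\le Ab_1+\varepsilon b_2$ for a fixed $A$ and all $\varepsilon>0$. Thus $T=O(r^{-n})$.

By \eqref{eq:conj},
\begin{equation}\label{eq:T}
(\nabla_V+\tfrac n2)T=\Delta T+\Rm*\,T .
\end{equation}
For $x\in(1,2)\times N$ and large $\ell$, let $U(x,s)$ denote the components of $r^nT$ at $\delta_\ell x$, where $s=-\ell^{-2}$. Then $\partial_s=\frac12\ell^3\partial_\ell$. By \eqref{eq:radial} and \eqref{eq:T}, $U$ solves a forward parabolic system whose principal part is the heat operator of $\ell^{-2}\delta_\ell^*g$. Its coefficients are bounded with all space derivatives, uniformly as $s\uparrow0$. Since $U$ is bounded, interior estimates bound all its space derivatives up to $s=0$. This means that $T\in S^{-n}$.

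Now \eqref{eq:T} shows that the components of $r\partial_r(r^nT)$ lie in $S^{-2}$. Integrating in $r$ gives $a$. The trace $\mathbf t(h)$ is the part of $a$ tangent to $N$.
\end{proof}

Fix a cutoff function $\chi(r)$ that is supported in $(r_0,\infty)\times N$ and equals $1$ near infinity. For a symmetric $2$-tensor $\kappa$ on $N$ put
\[
\tilde\kappa=\chi r^2\kappa .
\]
This is the change in $g_\gamma$ caused by changing the link by $\kappa$. If $\kappa\in C^{m+2,\alpha}(N)$, then $\tilde\kappa$ is bounded and $\nabla\tilde\kappa\in C^{m+1,\alpha}_1$. By \eqref{eq:radial}, also $L\tilde\kappa\in C^{m,\alpha}_1$.

\begin{proposition}[Green-type identity]\label{prop:green}
For $h\in\Ker L$, $u\in\X^m_1$ and $\kappa\in C^{m+2,\alpha}(N)$,
\begin{equation}\label{eq:green}
\int_M\langle L(\tilde\kappa+u),h\rangle\,e^fdv=\frac12\int_N\langle\kappa,\mathbf t(h)\rangle_\gamma\,dv_\gamma .
\end{equation}
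\end{proposition}

\begin{proof}
Put $w=\tilde\kappa+u$ and $T=e^fh$. The integrand on the left is $O(r^{-n-1})$. Since $e^f\nabla h=\nabla T-V\otimes T$, its integral over $\{r\le s\}$ equals
\[
\int_{\{r=s\}}\Big(\langle\nabla_{\mathbf n}w,T\rangle-\langle w,\nabla_{\mathbf n}T\rangle+\langle V,\mathbf n\rangle\langle w,T\rangle\Big),
\]
where $\mathbf n$ is the outer unit normal. The first two terms contribute $O(s^{-1})$. We have $\langle V,\mathbf n\rangle=s/2+O(s^{-1})$ and $u=O(s^{-1})$, so the third term tends to the right hand side of \eqref{eq:green}.
\end{proof}

\begin{lemma}\label{lem:onto}
Suppose that the expander is transverse, and let $E=\mathbf t(\Ker L)$. Then $E$ is a finite-dimensional space of smooth tensors on $N$, and the map
\[
E\times\X^m_1\to C^{m,\alpha}_1,\qquad(\kappa,u)\mapsto L(\tilde\kappa+u)
\]
is surjective.
\end{lemma}

\begin{proof}
By \eqref{eq:green} with $\kappa=0$, the range of $L$ on $\X^m_1$ is orthogonal to $\Ker L$. Since the index is zero, the range consists exactly of the elements of $C^{m,\alpha}_1$ orthogonal to $\Ker L$. Since $\mathbf t$ is injective, \eqref{eq:green} shows that every linear functional on $\Ker L$ is the pairing with $L\tilde\kappa$ for some $\kappa\in E$.
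\end{proof}

\section{Sufficient condition for a manifold structure}\label{sec:local}

\subsection{The soliton equation in DeTurck gauge}

Fix an expander $(M,g_0,f_0)$ asymptotic to $g_{\gamma_0}$, and fix $m\ge2$. In this section $\nabla$, $L$, $P$ and all norms refer to $g_0$ unless otherwise indicated, and $V_0=\nabla f_0$. For $\gamma$ near $\gamma_0$ in $C^{m+2,\alpha}(N)$ and small $u\in\X^m_1$, put
\[
g=g_0+\tilde\kappa+u,\qquad \kappa=\gamma-\gamma_0 .
\]
Let $W(g)^k=g^{ij}\big(\Gamma^k_{ij}(g)-\Gamma^k_{ij}(g_0)\big)$ be the DeTurck vector field, and define
\[
\Phi(\gamma,u)=\E\big(g,V_0+W(g)\big).
\]
A zero of $\Phi$ is a soliton, with $g-g_\gamma=O(r^{-1})$. The usual Ricci--DeTurck formula gives
\begin{equation}\label{eq:Phi}
\Phi=g^{ij}\nabla_i\nabla_jg+g^{-1}*g^{-1}*\nabla g*\nabla g+g^{-1}*g*\Rm_{g_0}+(\Lie_{V_0}-1)g .
\end{equation}
Here $(\Lie_{V_0}-1)g_0=2\Ric_{g_0}$, the tensor $(\Lie_{V_0}-1)\tilde\kappa$ has compact support, and $(\Lie_{V_0}-1)u=\nabla_{V_0}u+\Ric_{g_0}*\,u$. Hence $\Phi$ is a smooth map into $C^{m,\alpha}_1$. The linearization of $W$ at $g_0$ is $B$, so by \eqref{eq:lin},
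\begin{equation}\label{eq:DPhi}
D\Phi|_{(\gamma_0,0)}(\kappa,u)=L(\tilde\kappa+u).
\end{equation}

Let $\mathcal M$ be the set of triples $(g,V,\gamma)$ such that $g$ is an expander on $M$ with soliton field $V$, and \eqref{eq:ac} holds near infinity for the given identification of the ends. We give $\mathcal M$ the distance
\[
\|\gamma-\gamma'\|_{C^{m+8}(N)}+\|(g-\chi g_\gamma)-(g'-\chi g_{\gamma'})\|_{C^{m+8}_1}+\|V-V'\|_{C^{m+8}_1}.
\]
Its topology does not depend on $g_0$. By \eqref{eq:ac}, the tensors in the last two norms lie in the closure of the compactly supported smooth tensors. So $\mathcal M$ is separable.

The following is the precise form of Theorem~\ref{thm:criterion}.

\begin{theorem}\label{thm:local}
Suppose that $(M,g_0,f_0)$ is transverse. There are a neighborhood $\mathcal U$ of $(\gamma_0,0)$ in $C^{m+2,\alpha}(N)\times\X^m_1$, a neighborhood $\mathcal V$ of $(g_0,V_0,\gamma_0)$ in $\mathcal M$, and a closed nowhere dense set $\mathcal C\subset\Met(N)$ with the following properties.
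\begin{enumerate}
\item The set $\mathcal Z=\Phi^{-1}(0)\cap\mathcal U$ is a smooth Banach manifold, and the projection $(\gamma,u)\mapsto\gamma$ is Fredholm of index zero on $\mathcal Z$.
\item Every point of $\mathcal Z$ is a gradient soliton.
\item Every element of $\mathcal V$ is isometric to a point of $\mathcal Z$ with the same link.
\item If $\gamma\notin\mathcal C$, then the elements of $\mathcal V$ with link $\gamma$ are nondegenerate and fall into finitely many isometry classes.
\end{enumerate}
\end{theorem}

We need three lemmas, none of which uses transversality.

\begin{lemma}[DeTurck gauge]\label{lem:gauge}
For $(g,V,\gamma)\in\mathcal M$ sufficiently close to $(g_0,V_0,\gamma_0)$, there is a diffeomorphism $\varphi$ at distance $O(r^{-1})$ from the identity such that
\[
\varphi_*g=g_0+\tilde\kappa+u,\qquad \varphi_*V=V_0+W(\varphi_*g).
\]
In particular $\Phi(\gamma,u)=0$. As $(g,V,\gamma)\to(g_0,V_0,\gamma_0)$, we have $u\to0$ in $C^{m+6,\alpha}_1$ and in $\X^m_1$.
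\end{lemma}

\begin{proof}
Let $\tau(\varphi)$ be the tension field of $\varphi:(M,g)\to(M,g_0)$. The condition on $\varphi_*V$ is
\[
\tau(\varphi)+d\varphi(V)-V_0\circ\varphi=0 .
\]
Let $\exp$ be the exponential map of a fixed smooth metric that equals $g_{\gamma_0}$ near infinity. Put $\varphi_X(x)=\exp_xX(x)$ and
\[
G(g,V,X)=(d\exp_x|_X)^{-1}\big(\tau(\varphi_X)+d\varphi_X(V)-V_0\circ\varphi_X\big).
\]
Near infinity the flow of $V_0$ consists of homotheties of the cone, and these commute with $\exp$. Differentiating along the flow gives
\[
d\varphi_X(V_0)-V_0\circ\varphi_X=d\exp_x|_X\big([V_0,X]\big).
\]
So $G-[V_0,X]$ is a smooth function of $(x,g,\nabla g,V-V_0,X,\nabla X,\nabla^2X)$ whose derivatives are bounded uniformly in $x$. It vanishes when the last five arguments vanish. Therefore $G$ is a smooth map into $C^{m+5,\alpha}_1$ for small $X\in\X^{m+5}_1$, with $(g,V)$ varying in the norms that define $\mathcal M$. At $(g_0,V_0,0)$ we have $G=0$, and the derivative in $X$ is
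\[
X\mapsto\Delta X+\Ric(X)+[V_0,X]=PX .
\]
By Lemma~\ref{lem:fredholm} and the implicit function theorem, $G=0$ has a solution $X$ that is small in $C^{m+7,\alpha}_1$.

The map $\varphi=\varphi_X$ is then a diffeomorphism, and $\varphi_*g-g$ is small in $C^{m+6,\alpha}_1$. Hence $u$ is small in the same norm. The equation $\Phi=0$ and \eqref{eq:Phi} show that $\nabla_{V_0}u$ is small in $C^{m,\alpha}_1$.
\end{proof}

\begin{lemma}\label{lem:kernel}
In Lemma~\ref{lem:gauge}, let $(g,V,\gamma)$ be sufficiently close to $(g_0,V_0,\gamma_0)$. If $D_u\Phi|_{(\gamma,u)}$ is injective, then $g$ is nondegenerate.
\end{lemma}

\begin{proof}
Write $(g',V')=\varphi_*(g,V)$. Let $h$ be in the kernel of the Einstein operator of $g$, and let $(h',Z')=\varphi_*(h,B_gh)$. This is a soliton deformation of $(g',V')$, with Gaussian decay. The operator
\[
\X^{m+2}_1\to C^{m+2,\alpha}_1,\qquad Y\mapsto DW|_{g'}(\Lie_Yg')-[Y,V']
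\]
is close to $P$ by \eqref{eq:P}, so it is invertible. We can therefore choose $Y$ such that $w=h'+\Lie_Yg'$ satisfies
\[
Z'+[Y,V']=DW|_{g'}(w).
\]
Then $(w,DW|_{g'}(w))$ is a soliton deformation, so $w$ solves the linearization of \eqref{eq:Phi}. Since $w\in C^{m+3,\alpha}_1$, that equation gives $w\in\X^m_1$. By hypothesis $w=0$, and hence $Z'+[Y,V']=0$.

Pulling back by $\varphi$, we obtain a decaying vector field $Y_1$ with $h=\Lie_{Y_1}g$ and $B_gh=[Y_1,V]$. By \eqref{eq:P} and \eqref{eq:Pinj} for $g$, we have $Y_1=0$. So $h=0$.
\end{proof}

Bamler and Chen \cite{BC} show that the gradient property is preserved along $C^1$ paths of solitons asymptotic to cones. In our setting there is a direct argument.

\begin{lemma}\label{lem:gradient}
Every zero of $\Phi$ sufficiently close to $(\gamma_0,0)$ is a gradient soliton.
\end{lemma}

\begin{proof}
Let $V=V_0+W(g)$. On functions, $\Delta_V:=\Delta_g+V$ equals $g^{ij}\nabla_i\nabla_j+V_0$. So $\Delta_V-1:\X^m_0\to C^{m,\alpha}_0$ is invertible by Lemma~\ref{lem:fredholm}, and
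\[
(\Delta_V-1)f_0=(g^{ij}-g_0^{ij})\nabla_i\nabla_jf_0\in C^{m,\alpha}_0 .
\]
Hence there is $f\in f_0+\X^m_0$ with $\Delta_Vf=f$. Near infinity $\tilde\kappa(V_0,\cdot)=0$ and $u=O(r^{-1})$. It follows that $X=V-\nabla^gf$ is bounded.

We now compute with respect to $g$. The divergence and the trace of \eqref{eq:soliton} give $\Delta V+\Ric(V)=0$. Differentiating $\Delta_Vf=f$, and using \eqref{eq:soliton} and the Bochner formula, gives
\[
\Delta\nabla f+\Ric(\nabla f)+[V,\nabla f]=0 .
\]
Thus $\Delta X+\Ric(X)+[V,X]=0$. Since $\langle\nabla_XV,X\rangle=\Ric(X,X)+\frac12|X|^2$, we get
\[
\Delta_V|X|^2=2|\nabla X|^2+|X|^2 .
\]
For large $A$, the function $b=(f_0+A)^{1/2}$ satisfies $\Delta_Vb\le\frac12b$. The maximum principle gives $|X|^2\le\varepsilon b$ for all $\varepsilon>0$, so $X=0$.
\end{proof}

\subsection{Critical values of the projection}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
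By \eqref{eq:DPhi} and Lemmas~\ref{lem:fredholm} and~\ref{lem:onto}, there is a neighborhood $\mathcal U$ on which $D_u\Phi$ is Fredholm of index zero and $D\Phi$ is surjective on $E\times\X^m_1$. The implicit function theorem gives (1). The kernel of the differential of the projection at a point of $\mathcal Z$ is $\Ker D_u\Phi$. Lemma~\ref{lem:gradient} gives (2).

Write $\X^m_1=\Ker L\oplus\X'$, and let $\pi$ be a bounded projection onto the range of $L$. Apply the implicit function theorem to $\pi\Phi$. After shrinking $\mathcal U$, its zeros in $\mathcal U$ form a graph
\[
u=k+u'(\gamma,k),\qquad k\in\Ker L,\quad |k|<2\varepsilon,\quad\|\gamma-\gamma_0\|<2\varepsilon .
\]
Let $\mathcal Z'\subset\mathcal Z$ be the part where $|k|\le\varepsilon$ and $\|\gamma-\gamma_0\|\le\varepsilon$. Since $\Ker L$ is finite-dimensional, the projection is proper on $\mathcal Z'$. Let $\mathcal C$ be the set of smooth $\gamma$ for which $D_u\Phi$ fails to be invertible at some $(\gamma,u)\in\mathcal Z'$. By properness, $\mathcal C$ is closed.

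Fix $\gamma\in\mathcal C$. The set
\[
\{(e,u)\in E\times\X^m_1:\ (\gamma+e,u)\in\mathcal Z\}
\]
is a smooth manifold of dimension $\dim E$. It is second countable, since $(e,k)$ embeds it in a finite-dimensional space. The critical points of its projection to $E$ are the points where $D_u\Phi$ is not invertible. By Sard's theorem, $\gamma+e\notin\mathcal C$ for almost every small $e\in E$. The elements of $E$ are smooth, so $\mathcal C$ has empty interior in $\Met(N)$.

Choose $\mathcal V$ so small that Lemmas~\ref{lem:gauge} and~\ref{lem:kernel} apply, with $(\gamma,u)\in\mathcal Z'$. This gives (3). If $\gamma\notin\mathcal C$, then Lemma~\ref{lem:kernel} gives nondegeneracy. The fiber of $\mathcal Z'$ over $\gamma$ is compact and discrete, hence finite. This proves (4).
\end{proof}

\section{Unique continuation modulo diffeomorphisms}\label{sec:ucp}

We return to a single expander $(M,g,f)$. All tensors in this section are defined outside a compact set.

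\subsection{Improved decay when the soliton field is fixed}

\begin{lemma}\label{lem:decay}
Let $h\in\Ker L$ satisfy $\mathbf t(h)=0$. There is $Y\in e^{-f}S^{-n-1}$ with $[Y,V]=Bh$ such that $k=h-\Lie_Yg$ satisfies
\[
D\E(k,0)=0,\qquad e^fk\in S^{-\infty}.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:trace}, $Bh\in e^{-f}S^{1-n}$. Since $V=\frac r2\partial_r$, the vector field
\[
Y=2\int_1^\infty\delta_\ell^*(Bh)\,\frac{d\ell}\ell
\]
solves $[Y,V]=Bh$. We have $f-r^2/4\in S^0$, and for all $j\ge0$ and $p\in\mathbb R$,
\[
\int_1^\infty\big((\ell^2-1)r^2\big)^je^{-(\ell^2-1)r^2/4}\,\ell^{p}\,d\ell=O(r^{-2}).
\]
Differentiating $e^fY$ under the integral sign therefore gives $Y\in e^{-f}S^{-n-1}$.

For any vector field $Z$,
\begin{equation}\label{eq:Lieconj}
e^f\Lie_{e^{-f}Z}\,g=-V\otimes Z-Z\otimes V+\Lie_Zg ,
\end{equation}
and the first two terms vanish on $\nu^\perp$. So Lemma~\ref{lem:trace} shows that $T=e^fk$ satisfies
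\begin{equation}\label{eq:start}
T\in S^{-n},\qquad T^\top\in S^{-n-2}.
\end{equation}
The pair $(k,0)$ is the difference of the soliton deformations $(h,Bh)$ and $(\Lie_Yg,[Y,V])$. Hence $D\E(k,0)=0$, which by \eqref{eq:lin} means $Lk=\Lie_{Bk}g$. Put
\[
Z=e^fBk=-T(V)+\tfrac12(\tr T)V+BT .
\]
By \eqref{eq:conj} and \eqref{eq:Lieconj}, the equation becomes
\begin{equation}\label{eq:Tk}
\Delta T-(\nabla_V+\tfrac n2)T+\Rm*\,T=-V\otimes Z-Z\otimes V+\Lie_Zg .
\end{equation}

We claim that if $T\in S^p$ with $p\le-n$, then $T\in S^{p-2}$. We have $Z\in S^{p+1}$, so $\Lie_Zg$ and the left hand side of \eqref{eq:Tk} lie in $S^p$. Thus $V\otimes Z+Z\otimes V\in S^p$, which forces $Z\in S^{p-1}$. By the formula for $Z$,
\[
T(\nu)-\tfrac12(\tr T)\nu\in S^{p-2}.
\]
So the mixed components of $T$ lie in $S^{p-2}$, and so does $T(\nu,\nu)-\tr T^\top$. It remains to show that $T^\top\in S^{p-2}$.

For $p=-n$ this is \eqref{eq:start}. For $p<-n$, restrict \eqref{eq:Tk} to $\nu^\perp$. Since now $\Lie_Zg\in S^{p-2}$, and $\nabla_V\nu\in S^{-2}$, we get
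\[
(\nabla_V+\tfrac n2)T^\top\in S^{p-2}.
\]
By \eqref{eq:radial}, the components of $r\partial_r(r^nT^\top)$ lie in $S^{n+p-2}$. Since $r^nT^\top\to0$, integration from infinity gives $T^\top\in S^{p-2}$. This proves the claim, and the lemma follows by induction.
\end{proof}

\subsection{Carleman estimates}

For $\tau\ge1$ and $f>4$, put
\[
\Lambda(f)=\log f+2f^{-1/2},\qquad \omega=\frac1{f(f+\tau)},\qquad \|u\|_\tau^2=\int|u|^2e^{2f+2\tau\Lambda(f)}\,dv .
\]
The function $\Lambda$ is increasing. Its second term provides the convexity needed when $\tau$ is much larger than $f$. We write $J^2u=(u,\nabla u,\nabla^2u)$.

\begin{lemma}\label{lem:carleman}
For tensors of a fixed type there is a constant $C$ with the following property. If $a$ and $\tau$ are sufficiently large, and $u\in e^{-f}S^{-\infty}$ is supported in $\{f\ge a\}$, then
\begin{align}
\big\|\big(\tau(1+\tau/f)\big)^{1/2}u\big\|_\tau&\le C\|\Delta_fu\|_\tau,\label{eq:c1}\\
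\|\omega J^2u\|_\tau&\le Ca^{-1}\|\Delta_fu\|_\tau,\label{eq:c2}\\
\|f^{-1}u\|_\tau&\le C\|\omega\nabla_Vu\|_\tau.\label{eq:c3}
\end{align}
\end{lemma}

\begin{proof}
By cutting off at infinity, we may assume that $u$ has compact support. All constants below are independent of $a$ and $\tau$, and a prime denotes $d/df$. Put
\[
\sigma=\tau\Lambda',\qquad \theta=f\sigma=\tau(1-f^{-1/2}),\qquad b=1+2\sigma,\qquad \phi=\tfrac12f+\tau\Lambda .
\]
Then $\tau/2\le\theta\le\tau$ and $b\ge1+\tau/f$.

\emph{Proof of \eqref{eq:c1}.} Let $\psi=e^{f+\tau\Lambda}u$. Then $e^{f+\tau\Lambda}\Delta_fu=(H+A)\psi$, where
\[
H=\Delta+q,\qquad q=(\sigma+\sigma^2)|V|^2-\tfrac12\Delta f,\qquad A=-b\nabla_V-\Delta\phi .
\]
In $L^2(dv)$, the operator $H$ is symmetric and $A$ is antisymmetric. Integration by parts gives
\begin{align*}
2\int\langle H\psi,A\psi\rangle&=\int\Big(4\nabla^2\phi(\nabla\psi,\nabla\psi)+\big(bV(q)-\Delta^2\phi\big)|\psi|^2\Big)\\
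&\quad+O\Big(\int|\Rm|\,|\nabla\phi|\,|\psi|\,|\nabla\psi|\Big).
\end{align*}
By \eqref{eq:identities}, we have $\Delta\phi=O(b)$, $\Delta^2\phi=O(b/f)$ and $|\Rm||\nabla\phi|=O(bf^{-1/2})$. Also
\[
4\nabla^2\phi\ge b(1-C/f)g-C(\sigma/f)\,df\otimes df .
\]
The definition of $A$ gives
\[
(\sigma/f)|\nabla_V\psi|^2\le Cf^{-1}\big(|A\psi|^2+b|\psi|^2\big).
\]
For large $a$, the term with $A\psi$ is absorbed by $\int|A\psi|^2$. Thus, with $\beta=b(1-C/f)$ for a larger $C$,
\[
\int|(H+A)\psi|^2\ge\int\Big(|H\psi|^2+\beta|\nabla\psi|^2+b\big(V(q)-C\big)|\psi|^2\Big).
\]
Next,
\begin{align*}
\int\beta|\nabla\psi|^2&=-\int\langle H\psi,\beta\psi\rangle+\int(\beta q+\tfrac12\Delta\beta)|\psi|^2\\
&\ge-\int|H\psi|^2+\int(\beta q-Cb^2)|\psi|^2 .
\end{align*}
Both $|V|^2$ and $V(|V|^2)$ equal $f+O(1)$, and $f\sigma'=\theta'-\sigma$. Hence
\[
q=\theta+\theta\sigma+O(b^2),\qquad V(q)=-\theta\sigma+bf\theta'+O(b^2),\qquad q/f=O(b^2).
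\]
The terms $\theta\sigma$ cancel, and we obtain
\[
\int|(H+A)\psi|^2\ge\int b\,\big(\theta+bf\theta'-Cb^2\big)|\psi|^2 .
\]
Now $f\theta'=\frac12\tau f^{-1/2}\ge\frac12\sigma f^{1/2}$, so $bf\theta'\ge\sigma^2f^{1/2}$. Also $b^2\le2+8\sigma^2$. For large $a$ and $\tau$ the last parenthesis is therefore at least $\tau/4$. This proves \eqref{eq:c1}.

\emph{Proof of \eqref{eq:c2}.} Let $\lambda=(f+\tau)f^{-1/2}$. On a ball of radius $1/\lambda$, the functions $\lambda$, $\omega$ and $e^{f+\tau\Lambda}$ vary by a bounded factor, and $|V|\le C\lambda$. Apply the rescaled interior $W^{2,2}$ estimate on such balls, and sum over a cover with bounded overlap. This gives
\[
\|\omega J^2u\|_\tau\le C\|\omega\Delta_fu\|_\tau+C\|\omega\lambda^2u\|_\tau .
\]
We have $\omega\le f^{-1}$ and
\[
\omega\lambda^2=(f+\tau)f^{-2}\le2f^{-1}\big(\tau(1+\tau/f)\big)^{1/2}.
\]
So \eqref{eq:c2} follows from \eqref{eq:c1}.

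\emph{Proof of \eqref{eq:c3}.} Let $w=e^{2f+2\tau\Lambda}$ and $U=wf^{-1}\omega V$. For large $a$,
\[
\Div U=wf^{-1}\omega\big(2(1+\sigma)|V|^2+O(1)\big)\ge\tfrac12wf^{-2}.
\]
Integrate $\Div(|u|^2U)$ and apply the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ucp}]
Let $Y$ and $k$ be as in Lemma~\ref{lem:decay}. We must show that $k$ vanishes near infinity. The equation $D\E(k,0)=0$ says that
\[
\rho:=2D\Ric(k)=\Lie_Vk-k=\nabla_Vk+\Ric*\,k .
\]
In particular $\rho\in e^{-f}S^{-\infty}$. Put $K=J^2k$. The tensors $\nabla V$ and $\Rm*\,V$ are bounded with all derivatives. So differentiating twice gives
\begin{equation}\label{eq:ode}
|\nabla_VK|\le C|K|+C|J^2\rho| .
\end{equation}

For an arbitrary metric and vector field, we have the identity
\[
D\Ric|_g\big(\E(g,V)\big)=(\Delta_L+\Lie_V)\Ric_g .
\]
Indeed, $D\Ric$ sends $-2\Ric$ to $\Delta_L\Ric$, sends $g$ to $0$, and sends $\Lie_Vg$ to $\Lie_V\Ric$. Linearize this identity at the expander in the direction $(k,0)$. The left hand side contributes nothing, because $\E=0$ and $D\E(k,0)=0$. Hence
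\[
(L+1)\rho=-2\big(D\Delta_L(k)\big)\Ric .
\]
The right hand side is linear in $J^2k$, with coefficients that are $O(r^{-2})$. Therefore
\begin{equation}\label{eq:pde}
|\Delta_f\rho|\le C|\rho|+Cf^{-1}|K| .
\end{equation}

Let $\eta(f)$ be a cutoff function that vanishes for $f\le a$ and equals $1$ for $f\ge a+1$. Put
\[
I_1=\|\Delta_f(\eta\rho)\|_\tau,\qquad I_2=\|f^{-1}\eta K\|_\tau .
\]
Terms containing derivatives of $\eta$ are bounded by $C_ae^{\tau\Lambda(a+1)}$, with $C_a$ independent of $\tau$. By \eqref{eq:pde} and \eqref{eq:c1},
\[
I_1\le C\tau^{-1/2}I_1+CI_2+C_ae^{\tau\Lambda(a+1)} .
\]
By \eqref{eq:c3}, \eqref{eq:ode} and \eqref{eq:c2},
\[
I_2\le Ca^{-1}(I_2+I_1)+C_ae^{\tau\Lambda(a+1)} .
\]
Fix $a$ large. For all large $\tau$ we get $I_2\le C_a'e^{\tau\Lambda(a+1)}$. Since $\Lambda$ is strictly increasing, letting $\tau\to\infty$ shows that $K=0$ on $\{f>a+1\}$.
\end{proof}

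\section{Transverse expanders and generic cones}\label{sec:generic}

\subsection{Continuation into the interior}

In harmonic coordinates, \eqref{eq:soliton} and $\Delta V+\Ric(V)=0$ form an analytic elliptic system. So $g$ and $V$ are real analytic \cite{Iv}, and so is every $h\in\Ker L$. The next lemma is a variant of Nomizu's theorem on Killing fields \cite{No}.

\begin{lemma}\label{lem:continue}
Let $h$ be an analytic symmetric $2$-tensor on a connected analytic Riemannian manifold. Every local solution of $\Lie_Yg=h$ is analytic and can be continued along every path.
\end{lemma}

\begin{proof}
The Ricci identity gives $\nabla^2Y=\Rm*\,Y+\nabla h*g^{-1}$. So $(Y,\nabla Y)$ satisfies a linear ODE with analytic coefficients along geodesics. Take a normal ball centered at a point of the domain of $Y$. Solving the ODE along radial geodesics gives an analytic vector field on the whole ball that agrees with $Y$ near the center. By analyticity it solves $\Lie_Yg=h$ on the ball. The radii of normal balls are bounded below along any compact path, so we may repeat this step.
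\end{proof}

The following lemma is essentially due to O.~Munteanu and J.~Wang \cite{MW}. We give the proof to cover orbifolds.

\begin{lemma}\label{lem:connected}
Condition \textup{(c)} of Theorem~\ref{thm:transverse} implies condition \textup{(a)}.
\end{lemma}

\begin{proof}
Suppose that (a) fails. If $N$ is disconnected, put $M'=M$. Otherwise let $M'$ be the orbifold cover associated with the image of $\pi_1(N)$. In both cases $M'$ is complete and contains an isometric copy $\Omega$ of an end of $M$. Both $\Omega$ and its complement have infinite weighted volume.

For compactly supported $\zeta$, expanding $\int|\nabla\zeta+\zeta V|^2e^f\ge0$ gives
\begin{equation}\label{eq:poincare}
\int|\nabla\zeta|^2e^f\ge\int(\Delta f)\,\zeta^2e^f\ge\frac n2\int\zeta^2e^f .
\end{equation}
Let $v_0$ be a smooth function that equals the characteristic function of $\Omega$ outside a compact set. By \eqref{eq:poincare}, we can minimize the weighted Dirichlet energy over $v_0+W^{1,2}_0(e^fdv)$. The minimizer $v$ has finite energy and satisfies $\Delta_fv=0$. It is not constant, because $v-v_0\in L^2(e^fdv)$.

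The Bochner formula reads $\frac12\Delta_f|\nabla v|^2=|\nabla^2v|^2-\frac12|\nabla v|^2$. Combining it with \eqref{eq:poincare} for $\zeta=\eta|\nabla v|$, where $\eta$ is a cutoff function, we get
\[
\frac n2\int\eta^2|\nabla v|^2e^f\le\frac12\int\eta^2|\nabla v|^2e^f+\int|\nabla\eta|^2|\nabla v|^2e^f .
\]
Letting $\eta\to1$ gives $\nabla v=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transverse}]
By Lemma~\ref{lem:connected}, we may assume (a) or (b). Let $h\in\Ker L$ satisfy $\mathbf t(h)=0$. On each end, Proposition~\ref{prop:ucp} gives a decaying solution of
\begin{equation}\label{eq:system}
\Lie_Yg=h,\qquad[Y,V]=Bh .
\end{equation}
By Lemma~\ref{lem:continue}, a germ of any of these extends to the universal cover $\widetilde M$ of $M_\reg$. Both equations persist by analyticity. We claim that the extension descends to $M_\reg$ and agrees with the given solution on every end.

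In case (a) there is one end, and its preimage in $\widetilde M$ is connected. The extension agrees with the lift of $Y$ on this preimage. So it is invariant under deck transformations there, and hence everywhere.

In case (b), note that two local solutions of \eqref{eq:system} differ by a Killing field $\xi$ with $[\xi,V]=0$. This field also extends to $\widetilde M$, and it is enough to show that it vanishes. Let $N_1$ be the component in (b). The space $\widetilde M$ contains an open set $(r_0,\infty)\times\widehat N$, where $\widehat N$ covers $N_1$. There $\xi$ is invariant under dilations. Since $\ell^{-2}\delta_\ell^*g\to g_\gamma$ locally smoothly as $\ell\to\infty$, it is a Killing field of $g_\gamma$. It preserves $g_\gamma(V,V)=r^2/4$, so it is tangent to $\widehat N$ and is a Killing field of $\gamma$. By (b), it vanishes on this open set, and hence everywhere. This proves the claim.

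Near a singular point, Lemma~\ref{lem:continue} extends the lift of $Y$ across the center of a uniformizing ball. So $Y$ solves \eqref{eq:system} on all of $M$ and tends to zero at infinity. By \eqref{eq:P}, $PY=0$. By \eqref{eq:Pinj}, $Y=0$, and so $h=0$.
\end{proof}

\subsection{Generic links}

Generic metrics are known to have no local Killing fields; see for example \cite{BCS}. We need only the following simple version.

\begin{lemma}\label{lem:nokilling}
Condition \textup{(b)} holds on an open dense set $\mathcal O\subset\Met(N)$.
\end{lemma}

\begin{proof}
Fix $x\in N$. Let $\mathcal O$ be the set of metrics for which the covectors $d(\Delta_\gamma^jR_\gamma)(x)$, $0\le j\le n-2$, are linearly independent. This set is open. A Killing field on the universal cover of the component containing $x$ annihilates the functions $\Delta_\gamma^jR_\gamma$. So for $\gamma\in\mathcal O$ it vanishes near a lift of $x$, and hence everywhere.

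For density, replace $\gamma$ by $e^{2sv}\gamma$, where $v(y)=O(\operatorname{dist}(x,y)^{2j+3})$. This leaves the covectors of index less than $j$ unchanged. It changes the covector of index $j$ by
\[
-2(n-2)\,s\,d(\Delta_\gamma^{j+1}v)(x),
\]
and $d(\Delta_\gamma^{j+1}v)(x)$ can be prescribed. We apply this for $j=0,\dots,n-2$ in turn, with $s$ arbitrarily small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
Up to diffeomorphism, there are countably many compact orbifolds with isolated singularities and with boundary identified with $N$. By uniqueness of collars, every expander with link $N$ therefore belongs, up to isometry, to one of countably many spaces $\mathcal M$ as in Section~\ref{sec:local}.

By Theorem~\ref{thm:transverse}, every element of $\mathcal M$ with link in $\mathcal O$ is transverse. It thus has a neighborhood $\mathcal V$ and a closed nowhere dense set $\mathcal C$ as in Theorem~\ref{thm:local}. Each $\mathcal M$ is a separable metric space. So countably many neighborhoods $\mathcal V_i$ cover all expanders with link in $\mathcal O$. Put
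\[
\mathcal G=\mathcal O\setminus\bigcup_i\mathcal C_i .
\]
This set is residual. For $\gamma\in\mathcal G$, Theorem~\ref{thm:local}(4) shows that each $\mathcal V_i$ contains finitely many expanders with link $\gamma$ up to isometry, and that all of them are nondegenerate.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:degree}]
We use the following results of \cite[Section~1.3]{BC}. Consider a cone over $\partial X$ with nonnegative scalar curvature. Suppose that every gradient expanding soliton on the interior of $X$ that has nonnegative scalar curvature and is asymptotic to this cone has $\Ker L=0$. Then these solitons are finite in number, modulo diffeomorphisms fixing $\partial X$, and $\deg_{\exp}(X)$ is the stated signed count. Moreover $\deg_{\exp}(D^4/\Gamma)=1$.

When the link is smooth, these solitons satisfy \eqref{eq:ac} for all $j$. This follows from the local derivative estimates for the associated Ricci flow, whose initial metric $g_\gamma$ is smooth away from the vertex. By Theorem~\ref{thm:generic}, the hypothesis above therefore holds for every $\gamma\in\mathcal G$ with $R_\gamma>6$. These metrics form a residual subset of the open set $\{R_\gamma>6\}$.
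\end{proof}

\end{document}
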